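\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\newcommand{\G}{\mathrm{G}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Ess}{\mathcal{E}_{\mathrm{ess}}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\bfi}{\mathbf{i}}
\newcommand{\hn}{\widehat{\nabla}}
\newcommand{\di}{\mathrm{d}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\vol}{vol}
\newtheorem{pro}{Proposition}[section]
\newtheorem{teo}[pro]{Theorem}
\newtheorem{lema}[pro]{Lemma}
\newtheorem*{teoNS}{Theorem NS}
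\theoremstyle{definition}
\newtheorem{rema}[pro]{Remark}

\title[Einstein deformations of squashed $3$-Sasaki metrics]{Einstein deformations of squashed $3$-Sasaki metrics and nearly $\G_2$ structures on Eschenburg spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every Einstein metric near the second Einstein metric $g_{1/\sqrt5}$ of a compact $3$-Sasaki $7$-manifold comes from a nearly $\G_2$ structure, and that the Einstein and nearly $\G_2$ deformation problems have the same integrable directions at every order. We show that $g_{1/\sqrt5}$ is a rigid Einstein metric on each $3$-Sasaki Eschenburg space $\cS(p)$, including the Aloff--Wallach space $N(1,1)$. As an application we construct proper nearly $\G_2$ structures with abelian isometry algebra on infinitely many simply connected manifolds.
\end{abstract}
\maketitle
\tableofcontents

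\section{Introduction}
\subsection{Background on nearly $\G_2$ manifolds}
A positive $3$-form $\varphi$ on a compact connected manifold $M^7$ is \emph{nearly $\G_2$} if $\di\varphi=\tau_0\star\varphi$ for a constant $\tau_0\neq0$. Its metric $g$ then satisfies $\Ric=Eg$ with $E=\frac38\tau_0^2$ and carries a real Killing spinor. We call $\varphi$ \emph{proper} if the Killing spinors with that Killing number form a line. For simply connected $M$ this means that the cone has holonomy $\mathrm{Spin}(7)$.

Let $g_1$ be a $3$-Sasaki metric on $M^7$, with Reeb fields $\xi_1,\xi_2,\xi_3$ spanning the distribution $\cV$, and let $\cH=\cV^\perp$. Throughout the paper $s=1/\sqrt5$. The \emph{squashed} metric $g_s=s^2g_1|_{\cV}+g_1|_{\cH}$ has $E=\frac{54}5$ and is induced by a proper nearly $\G_2$ form $\varphi_s$ \cite{GS,FKMS}. Apart from these and the homogeneous ones, the only simply connected proper example that we know of is the cohomogeneity one structure on the Berger space recently obtained, with computer assistance, by Salamon and Singhal \cite{SS}.

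\subsection{Background on deformations}
The infinitesimal deformation spaces of $g$ and $\varphi$ are \cite{Ko1,AS}
\[
\Ess(g)=\{h:\tr h=0,\ \delta h=0,\ \Delta_Lh=2Eh\},\qquad
\cE(\varphi)=\{\gamma\in\Omega^3_{27}:\star\di\gamma=-\tau_0\gamma\}.
\]
They are compared through the map $\bfi(h)=\sum_i he^i\wedge(e_i\lrcorner\varphi)$ on trace free symmetric tensors. We call $h\in\Ess(g)$ \emph{integrable to order $m$} if some smooth curve $g_t=g+2th+O(t^2)$ satisfies $\Ric^{g_t}-Eg_t=O(t^{m+1})$. Likewise $\gamma\in\cE(\varphi)$ is integrable to order $m$ if some curve $\varphi_t=\varphi+t\gamma+O(t^2)$ satisfies $\di\varphi_t-\tau_0\star_t\varphi_t=O(t^{m+1})$. By Moser's argument it makes no difference to require a constant volume form. The metric $g$ is \emph{rigid} if all $g'$ in some $C^\infty$ neighbourhood of $g$ with $\Ric^{g'}=Eg'$ are isometric to $g$.

Our starting point is the main theorem of Nagy and Semmelmann. In it $\Delta_b$ is the Laplacian on basic functions, those annihilated by the Reeb fields.

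\begin{teoNS}[{\cite[Theorem 1.1]{NS2}}]
On any compact $3$-Sasaki $7$-manifold we have $\bfi(\Ess(g_s))=\cE(\varphi_s)$. The map
\[
\varepsilon(f)=\tfrac{\sqrt5}{6}\mathcal L_{\grad f}\varphi_s+\tfrac{12}{\sqrt5}f(\varphi_s-2s^3\xi^{123})-2\grad f\lrcorner\vol_{\cH}
\]
is an isomorphism from $\ker(\Delta_b-24)$ onto $\cE(\varphi_s)$. The form $\varepsilon(f)$ is integrable to order $2$ if and only if
\begin{equation}\label{obs}
f^2\perp\ker(\Delta_b-24)\quad\text{in }L^2.
\end{equation}
\end{teoNS}

Remarks 1.2 and 1.4 of \cite{NS2} leave four questions open. Are all small Einstein deformations of $g_s$ nearly $\G_2$? Do the two obstructions agree at second order? Is $g_s$ rigid on the Aloff--Wallach space $N(1,1)$, where $\varphi_s$ is known to be rigid \cite{NS1,DS}? Can $\Delta_b$ have eigenvalues in $(16,24)$? We show that the answer to each is yes.

\subsection{Main results}
The first result extends the identification in Theorem NS from first order to all orders and to actual solutions, with no additional hypothesis.

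\begin{teo}\label{main1}
Let $M^7$ be a compact connected $3$-Sasaki manifold.
\begin{itemize}
\item[(i)] In a $C^1$ neighbourhood of $g_s$, every metric $g'$ with $\Ric^{g'}=\frac{54}5g'$ is induced by a proper nearly $\G_2$ structure.
\item[(ii)] For every $m\geq1$, a tensor $h\in\Ess(g_s)$ is integrable to order $m$ if and only if $\bfi(h)$ is. In particular $\bfi^{-1}\varepsilon(f)$ is integrable to order $2$ exactly when \eqref{obs} holds.
\item[(iii)] In a $C^\infty$ neighbourhood of $g_s$, every metric $g'$ as in (i) becomes invariant under $\xi_1,\xi_2,\xi_3$ after a diffeomorphism. If no non-zero $f\in\ker(\Delta_b-24)$ satisfies \eqref{obs}, then $g_s$ is rigid.
\end{itemize}
\end{teo}

We prove (i) and (ii) for every proper nearly $\G_2$ structure such that
\begin{equation}\label{hyp}
\bfi(\Ess(g))=\cE(\varphi).
\end{equation}
The closest results of this kind are those of Koiso for K\"ahler--Einstein metrics \cite{Ko2}, and of M.~Wang and Dai--Wang--Wei for parallel spinors \cite{WaM,DWW}. They use the integrability of the deformations of the special structure, which fails here. The statement is not automatic for Killing spinors: van Coevering \cite{vC} found Einstein deformations of $3$-Sasaki metrics which destroy one of the three.

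Next let $p=(p_1,p_2,p_3)$ be a triple of pairwise coprime positive integers, and let $\cS(p)$ be the $3$-Sasaki reduction of $S^{11}$ by the circle with weights $p$, due to Boyer, Galicki and Mann \cite{BGM}. Thus $\cS(1,1,1)=N(1,1)$.

\begin{teo}\label{main2}
\begin{itemize}
\item[(i)] For $p\neq(1,1,1)$ the basic Laplacian of $\cS(p)$ has exactly one eigenvalue $\nu(p)$ in $(0,24]$, not counting multiplicity. It satisfies $16<\nu(p)<24$ and $\inf_p\nu(p)=16$. In particular $\Ess(g_s)=0$.
\item[(ii)] The Einstein metric $g_s$ on $\cS(p)$ is rigid for every $p$, including $p=(1,1,1)$.
\end{itemize}
\end{teo}

These metrics do move if the manifold is allowed to change. Consider the lattice
\[
\Lambda=\{(k,l)\in\Z^3\times\Z^3:\textstyle\sum k_i=\sum l_i\}/\Z(1,\dots,1)
\]
of rank $4$. An element $V=(k,l)$ defines the circle action $A\mapsto\mathrm{diag}(z^{k_i})A\,\mathrm{diag}(z^{-l_i})$ on $\mathrm{SU}(3)$. If this action is free we call $V$ \emph{free}. The quotient $M_V$ is then a simply connected $7$-manifold, an Eschenburg space \cite{Es}. One recovers $\cS(p)$ from $V_p=(p,(0,0,\sum p_i))$.

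\begin{teo}\label{main3}
\begin{itemize}
\item[(i)] There is an open cone $\mathcal C\subset\Lambda\otimes\R$, containing every $V_p$, such that $M_V$ has a proper nearly $\G_2$ structure for each free $V\in\mathcal C$.
\item[(ii)] Infinitely many homotopy types of Eschenburg spaces carry a proper nearly $\G_2$ structure whose Killing fields form the abelian Lie algebra $\R^3$. These metrics are not homogeneous, not of cohomogeneity one, and not squashed $3$-Sasaki.
\item[(iii)] For infinitely many $p$, the manifold $\cS(p)$ carries a second proper nearly $\G_2$ structure, whose metric is not homothetic to $g_s$.
\end{itemize}
\end{teo}

Near $V_{(1,1,1)}$ existence comes from the obstruction itself, a quadratic map of degree $-2$.

\begin{rema}
We do not know whether $g_s$ is rigid on \emph{every} $3$-Sasaki $7$-manifold. By Theorem \ref{main1} this is now a question about $\mathfrak{su}(2)$-invariant nearly $\G_2$ structures, and a counterexample would need a non-zero solution of \eqref{obs} in $\ker(\Delta_b-24)$.
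\end{rema}

\subsection{Outline of the paper}
Section \ref{prel} fixes conventions. In section \ref{pers} we bound the failure of a Dirac eigenspinor to be Killing by the failure of the metric to be Einstein. Section \ref{red} combines this with a finite dimensional reduction to prove Theorem \ref{main1}. In section \ref{spec} we prove Theorem \ref{main2}. The main observation there is that a certain quadratic form depends affinely on the normalised reciprocals of the $p_i$, and interpolates between those of $\mathbb CP^2$ and $S^4$. In section \ref{twist} we write the equations on $M_V$ as perturbed equations on a fixed manifold and prove Theorem \ref{main3}.

\section{Preliminaries}\label{prel}
\subsection{Spinors and $\G_2$ structures}
We refer to \cite{BFGK,FKMS,Br} for the following facts. Let $\varphi$ be nearly $\G_2$, with metric $g$ and cross product $\times$. The real spinor bundle is $\mathbb S=\R\psi\oplus TM\cdot\psi$, where $\psi$ has unit length and
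\[
X\cdot Y\cdot\psi=-\la X,Y\ra\psi+(X\times Y)\cdot\psi .
\]
Any unit spinor, for any metric, defines a $\G_2$ structure by this formula. The covariant derivative of the spinor and the pair $(\di\varphi,\di{\star\varphi})$ determine each other by pointwise linear maps. In this way $\di\varphi=\tau_0\star\varphi$ corresponds to $\nabla_X\psi=\mu X\cdot\psi$, where $8|\mu|=|\tau_0|$ and $E=24\mu^2$. We often use $\sum_ie_i\cdot X\cdot e_i=5X$ for an orthonormal frame $\{e_i\}$.

Write another metric as $g'=g(b\,\cdot,b\,\cdot)$ with $b$ positive and symmetric. As in \cite{BG} we use $\mathbb S$ as its spinor bundle, with $X$ acting as $bX$ and with connection
\begin{equation}\label{conn}
\nabla'_X=\nabla_X+\tfrac14\sum_ie_i\cdot B_Xe_i,\qquad B_X=b\circ\nabla^{g'}_X\circ b^{-1}-\nabla^g_X .
\end{equation}
Only the $1$-jet of $g'$ enters here. For $g'$ the spinor $\psi$ defines the form $b^*\varphi$.

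For any metric put $\rho=\Ric-E$, viewed as an endomorphism, and $\hn_X=\nabla_X-\mu X\cdot$. This is a metric connection with curvature $\widehat R(X,Y)=R^{\mathbb S}(X,Y)+\mu^2[X\cdot,Y\cdot]$. The spinorial Ricci identity and the Lichnerowicz formula for the Dirac operator $D$ become
\begin{equation}\label{ids}
\sum_ie_i\cdot\widehat R(e_i,X)=\tfrac12\rho(X)\cdot\,,\qquad
\hn^*\hn=(D+7\mu)(D-5\mu)-\tfrac14\tr\rho .
\end{equation}
We also write $D$ for the twisted Dirac operator on $\Omega^1(M,\mathbb S)$, and $c(\Psi)=\sum_ie_i\cdot\Psi(e_i)$.

\subsection{The squashed metric}
The forms $\xi^a=g_1(\xi_a,\cdot)$ satisfy
\begin{equation}\label{str}
\di\xi^a=-2\xi^b\wedge\xi^c+2\omega_a
\end{equation}
for cyclic $abc$. Here $\omega_a=g_1(J_a\cdot,\cdot)$ is horizontal and the $J_a$ are anticommuting orthogonal complex structures on $\cH$. We need a criterion for properness that can be applied on other manifolds.

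\begin{lema}\label{proper}
A nearly $\G_2$ manifold with $E=\frac{54}5$ is proper if its curvature tensor at some point is close enough, under a linear isometry, to that of $g_s$ at a point of $M$.
\end{lema}
\begin{proof}
A second Killing spinor can be taken of the form $v\cdot\psi$ with $|v|=1$. The curvature $\widehat R$ is the spinorial action of the Weyl tensor $W$ and annihilates both spinors, so $W(\cdot,\cdot)v=0$. Hence $R(v,Z)Z=\frac95v$ for every unit vector $Z\perp v$. Choose $Z$ to correspond to a vertical vector on $M$. That vector extends to a unit Killing field of $g_s$, whose Jacobi operator is $-(\nabla Z)^2$. By \eqref{str} its eigenvalues are $0$, $5$ and $\frac15$, none of which is close to $\frac95$.
\end{proof}

\section{Persistence of the Killing spinor}\label{pers}
In this section $\varphi$ is any proper nearly $\G_2$ structure satisfying \eqref{hyp}.

\subsection{A vanishing result}
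For a field of endomorphisms $A$ define
\[
\Phi_A(X)=AX\cdot\psi,\qquad(\curl A)X=\sum_ie_i\times(\nabla_{e_i}A)X .
\]
The map $A\mapsto\Phi_A$ is isometric, and
\begin{equation}\label{DPhi}
(D\Phi_A)(X)=-\sum_i\la(\nabla_{e_i}A)X,e_i\ra\psi+\Phi_{\curl A+5\mu A}(X).
\end{equation}
The next lemma is known, see \cite{WaM,WaC,Oh}. We include the computation because the signs matter. As usual TT means symmetric, trace free and divergence free.

\begin{lema}\label{lin}
Let $h$ be a TT tensor.
\begin{itemize}
\item[(i)] $(D+5\mu)(D-7\mu)\Phi_h=\Phi_{(\Delta_L-2E)h}$.
\item[(ii)] If $\bfi(h)\in\cE(\varphi)$ then $D\Phi_h=7\mu\Phi_h$, and $\frac{\di}{\di t}\big|_0\hn^{g_t}\psi=0$ for $g_t=g+2th+O(t^2)$.
\end{itemize}
\end{lema}
\begin{proof}
(i) The Killing equation and the Weitzenb\"ock formula give
\begin{align*}
\nabla^*\nabla\Phi_h&=\Phi_{\nabla^*\nabla h}+2\mu(D-5\mu)\Phi_h+7\mu^2\Phi_h,\\
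D^2\Phi_h&=\nabla^*\nabla\Phi_h+42\mu^2\Phi_h-2\sum_iR^{\mathbb S}(\cdot,e_i)(he_i\cdot\psi).
\end{align*}
As $\widehat R\psi=0$, the last term equals $-2\Phi_{\mathring Rh}-4\mu^2\Phi_h$. Now use $\Delta_L-2E=\nabla^*\nabla-2\mathring R$.

(ii) In \eqref{conn} we have $\dot b=h$ and $\la\dot B_XY,Z\ra=(\nabla_Yh)(X,Z)-(\nabla_Zh)(X,Y)$. Hence
\[
\tfrac{\di}{\di t}\big|_0\hn^{g_t}\psi=\Phi_{\frac12\curl h-\mu h}.
\]
The forms $b_t^*\varphi$ have derivative $\bfi(h)\in\Omega^3_{27}$ at $t=0$, so their Hodge duals have derivative $-{\star\bfi(h)}$. They therefore solve the nearly $\G_2$ equation up to $O(t^2)$, and the left hand side vanishes. Thus $\curl h=2\mu h$, and \eqref{DPhi} concludes.
\end{proof}

\begin{pro}\label{van}
If $\Phi=\Phi_A$ satisfies $c(\Phi)=0$, $\hn^*\Phi=0$ and $D\Phi=-5\mu\Phi$, then $A=0$.
\end{pro}
\begin{proof}
Split $A=h+\beta$ into symmetric and skew parts. From
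\[
c(\Phi)=-(\tr A)\psi+\sum_i(e_i\times Ae_i)\cdot\psi
\]
we get $\tr h=0$ and $\beta\in\mathfrak g_2$. The equation $\hn^*\Phi=0$ then reads $\sum_i(\nabla_{e_i}A)e_i=0$. By \eqref{DPhi} the transpose of $A$ has the same property, and $\curl A=-10\mu A$. In particular $h$ is TT.

For every TT tensor $k$, Lemma \ref{lin}(i) and the self-adjointness of $D$ give
\[
((\Delta_L-2E)h,k)_{L^2}=(\Phi,(D+5\mu)(D-7\mu)\Phi_k)_{L^2}=0 .
\]
Since $\Delta_L$ preserves TT tensors, $h\in\Ess(g)$. By \eqref{hyp} and Lemma \ref{lin}(ii), $D\Phi_h=7\mu\Phi_h$. So $\Phi_h$ is orthogonal to $\Phi$, that is $\|h\|^2=0$.

It remains to exclude $\curl\beta=-10\mu\beta$. Write $X^\times$ for the map $Y\mapsto X\times Y$. These maps form $\mathfrak g_2^\perp\subset\mathfrak{so}(7)$, and
\[
[\beta,X^\times]=(\beta X)^\times,\qquad \tr(X^\times Y^\times)=-6\la X,Y\ra .
\]
As $X^\times$ acts on $\psi$ by $\frac32X\cdot\psi$, the connection $\nabla_X-\frac{2\mu}3X^\times$ preserves $\psi$, hence also $\mathfrak g_2$. Thus $\nabla_X\beta\equiv-\frac{2\mu}3(\beta X)^\times$ modulo $\mathfrak g_2$, and
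\[
\la\curl\beta,\beta\ra=-\tfrac12\sum_i\tr\big(e_i^\times[\nabla_{e_i}\beta,\beta]\big)
=-\tfrac\mu3\sum_i\tr\big(e_i^\times(\beta^2e_i)^\times\big)=-2\mu|\beta|^2 .
\]
This forces $\beta=0$.
\end{proof}

\subsection{The main estimate}
By \eqref{ids} and properness, $-7\mu$ is a simple eigenvalue of $D$ on $\mathbb S$. If $g'\to g$ in $C^1$, the Dirac operators converge in norm as maps $H^1\to L^2$. So for $g'$ near $g$ there is a unique eigenvalue near $-7\mu$, and it is simple. We write
\[
D'\psi'=(\lambda-7\mu)\psi',
\]
where $|\psi'|^2$ has mean value $1$, and $(\lambda,\psi')\to(0,\psi)$ in $\R\times H^1$ as $g'\to g$.

\begin{teo}\label{est}
There is a constant $C$ such that all $g'$ in a $C^1$ neighbourhood of $g$ satisfy
\[
\|\hn'\psi'\|_{L^2}\leq C\|\Ric^{g'}-Eg'\|_{C^0}.
\]
\end{teo}
\begin{proof}
Put $\Psi=\hn'\psi'$ and take all operators with respect to $g'$. By \eqref{ids},
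\begin{equation}\label{P1}
c(\Psi)=\lambda\psi',\qquad\hn^*\Psi=\big(\lambda(\lambda-12\mu)-\tfrac14\tr\rho\big)\psi' .
\end{equation}
Moreover $\widehat R(e_i,X)\psi'=(\hn_{e_i}\Psi)(X)-(\hn_X\Psi)(e_i)$, while
\begin{align*}
\sum_ie_i\cdot(\hn_{e_i}\Psi)(X)&=(D\Psi+7\mu\Psi)(X),\\
\sum_ie_i\cdot(\hn_X\Psi)(e_i)&=\nabla_Xc(\Psi)+\mu X\cdot c(\Psi)+2\mu\Psi(X).
\end{align*}
Subtracting and using \eqref{ids} we find
\begin{equation}\label{P2}
(D\Psi+5\mu\Psi)(X)=\lambda\big(\Psi(X)+2\mu X\cdot\psi'\big)+\tfrac12\rho(X)\cdot\psi'.
\end{equation}

Suppose the theorem fails. Then there are metrics $g_n\to g$ in $C^1$ such that $N_n=\|\Psi_n\|_{L^2}>0$ and $\|\rho_n\|_{C^0}=o(N_n)$. Note that $N_n\to0$. Pairing the second equation in \eqref{P1} with $\psi_n$ gives
\[
|\lambda_n|\leq C(N_n^2+\|\rho_n\|_{C^0})=o(N_n).
\]
So the right hand sides of \eqref{P1} and \eqref{P2} are $o(N_n)$ in $L^2$.

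The twisted Dirac operators also converge in norm from $H^1$ to $L^2$, so they satisfy a uniform elliptic estimate. By \eqref{P2} the sequence $\Psi_n/N_n$ is bounded in $H^1$. A subsequence converges, weakly in $H^1$ and strongly in $L^2$, to some $\Phi$ of norm $1$. With respect to $g$,
\[
c(\Phi)=0,\qquad\hn^*\Phi=0,\qquad D\Phi=-5\mu\Phi,
\]
and in particular $\Phi$ is smooth.

The $1$-form $\la\Phi,\psi\ra$ is coclosed, since $\hn\psi=0$ and $\hn^*\Phi=0$. It is also the $L^1$ limit of the exact forms $N_n^{-1}\la\Psi_n,\psi_n\ra=\frac12N_n^{-1}\di|\psi_n|^2$. Hence it is orthogonal to itself and vanishes. This means that $\Phi=\Phi_A$ for some $A$, contradicting Proposition \ref{van}.
\end{proof}

\section{The local Einstein moduli space}\label{red}
\subsection{Finite dimensional reduction}
We recall Koiso's reduction \cite{Ko2}, \cite[Chapter 12]{Be} in a form that can be perturbed in section \ref{twist}. Let $(M^7,g)$ be Einstein with $E>0$ and not a round sphere, and put $\cE=\Ess(g)$. Set
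\[
\cG(g')=\Ric^{g'}-\tfrac12\mathrm{scal}^{g'}g'+\tfrac52Eg'.
\]
This tensor is divergence free for $g'$, and vanishes exactly when $\Ric^{g'}=Eg'$. Its linearisation $L$ at $g$ is formally self-adjoint, with $L\delta^*=0$ and $\delta L=0$.

\begin{lema}\label{Fred}
For $j\geq1$ and $0<\alpha<1$ the map $L:\ker\delta\cap C^{j+2,\alpha}\to\ker\delta\cap C^{j,\alpha}$ has kernel $\cE$, and its image is the orthogonal complement of $\cE$.
\end{lema}
\begin{proof}
We have $\tr Lh=-\frac52(\Delta\tr h+\delta\delta h-E\tr h)$, and $2L=\Delta_L-2E$ on TT tensors. By the Lichnerowicz--Obata theorem, $\Delta-E$ and $6\Delta-7E$ are invertible on functions. The first fact identifies the kernel. Let $k\in\ker\delta$ be orthogonal to $\cE$. By the second fact there is a function $u$ for which $k-L(ug)$ is TT. This tensor is still orthogonal to $\cE$, so it equals $Lh$ for a TT tensor $h$. The projection of $h+ug$ to $\ker\delta$ is a preimage of $k$.
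\end{proof}

Let $\Pi$ be the $L^2$ projection onto $\ker\delta$. By the implicit function theorem, for small $x\in\cE$ there is a unique small $y\in\ker\delta\cap\cE^\perp\cap C^{3,\alpha}$ such that $g_x=g+x+y$ satisfies
\[
\kappa(x):=\Pi\cG(g_x)\in\cE .
\]
Both $g_x$ and $\kappa(x)$ are smooth in $x$ and equivariant under the isometries of $g$. Moreover $y=O(|x|^2)$ and $\kappa=\kappa_2+O(|x|^3)$ with $\kappa_2$ quadratic.

Let $\delta'$ be the divergence of $g_x$ and $\cG=\cG(g_x)$. Ellipticity of $\delta\delta^*$ and the Bianchi identity give
\[
\|\cG-\Pi\cG\|_{C^{1,\alpha}}\leq C\|\delta\cG\|_{C^{0,\alpha}}=C\|(\delta-\delta')\cG\|_{C^{0,\alpha}}\leq\tfrac12\|\cG\|_{C^{1,\alpha}}
\]
for small $x$. Therefore
\begin{equation}\label{Bianchi}
\|\cG(g_x)\|_{C^{1,\alpha}}\leq C|\kappa(x)| .
\end{equation}
If $\kappa_2(x)=0$ it follows that $\cG(g_{tx})=O(t^3)$. The $2$-jet of this curve at $t=0$ consists of smooth tensors by Lemma \ref{Fred}. Thus
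\begin{equation}\label{k2}
\kappa_2(x)=0\ \Longrightarrow\ x\text{ is integrable to order }2 .
\end{equation}
Finally, by Ebin's slice theorem \cite{Eb} every metric near $g$ is isometric to some $g+k$ with $k\in\ker\delta$ small. Hence every solution of $\cG=0$ near $g$ is isometric to some $g_x$ with $x$ small and $\kappa(x)=0$.

\subsection{Proof of Theorem \ref{main1}}
By Theorem NS the proper structure $\varphi=\varphi_s$ satisfies \eqref{hyp}.

(i) By Theorem \ref{est}, $\psi'$ is a Killing spinor for $g'$. Its Dirac eigenvalue is simple, so the resulting nearly $\G_2$ structure is proper.

(ii) Let $g_t=g+2th+O(t^2)$ be Einstein up to $O(t^{m+1})$. The eigenspinors $\psi_t$ belong to a simple eigenvalue, so they are smooth jointly in $t$ and the point of $M$. By Theorem \ref{est} the Taylor coefficients of $\hn^{g_t}\psi_t$ vanish up to order $m$. The same then holds for $\di|\psi_t|^2$, so we may replace $\psi_t$ by $\psi_t/|\psi_t|$. The associated forms $\varphi_t$ are nearly $\G_2$ up to $O(t^{m+1})$.

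By Lemma \ref{lin}(ii) we have $\hn\dot\psi_0=0$. As $\dot\psi_0\perp\psi$, properness gives $\dot\psi_0=0$, and hence $\dot\varphi_0=\bfi(h)$.

Conversely, if $\varphi_t$ is nearly $\G_2$ up to $O(t^{m+1})$, its unit spinor satisfies $\hn^{g_t}\psi_t=O(t^{m+1})$. The first identity in \eqref{ids} gives $\rho_t=O(t^{m+1})$. The last claim in (ii) now follows from Theorem NS.

(iii) The formula for $\varepsilon$ shows that the Reeb flows fix every $x\in\cE$. By equivariance they preserve every $g_x$. If \eqref{obs} has no non-zero solution, then (ii) and \eqref{k2} give $|\kappa_2(x)|\geq c|x|^2$ with $c>0$. So $0$ is an isolated zero of $\kappa$, and $g_s$ is rigid. \qed

\section{The basic spectrum of $\cS(p)$}\label{spec}
Set $q_i=p_i^{-1}/\sum_jp_j^{-1}$, so that $q$ is an interior point of the standard simplex $\Sigma\subset\R^3$. On $\bbH^3$ define
\[
y_i=q_i^{-1}\,\bar u_i\,\mathrm i\,u_i\in\mathrm{Im}\,\bbH,\qquad\ell_i=|y_i|=q_i^{-1}|u_i|^2 .
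\]
By \cite{BGM}, $\cS(p)$ is the Riemannian quotient of
\[
P_p=\{u\in S^{11}:y_1+y_2+y_3=0\}
\]
by the circle with weights $p$ in the torus $T^3$ acting from the left. The Reeb fields generate right multiplication by $\mathrm{Sp}(1)$. We split the basic eigenfunctions according to their $T^3$-weights.

\subsection{Non-zero weights}
\begin{lema}\label{weights}
Every eigenvalue $\nu\leq24$ of $\Delta_b$ has a $T^3$-invariant eigenfunction.
\end{lema}
\begin{proof}
Let $F$ be a complex basic eigenfunction of weight $m\in\Z^3\setminus\{0\}$, and put $|m|=\sum|m_i|$. Then $\sum m_ip_i=0$. Also $|m|$ is even, because $-1\in\mathrm{Sp}(1)$ acts as $(-1,-1,-1)\in T^3$.

For suitable signs, $(\pm1,\pm1,\pm1)$ generates a field $X$ on $\cS(p)$ with $XF=\mathrm i|m|F$. It comes from a unit field on $S^{11}$, so $|X|\leq1$ for $g_1$. Consider
\[
\Omega=\sum_a\xi^a(X)\,\di\xi^a .
\]
As $X$ preserves $\xi^a$, the horizontal gradient of $\xi^a(X)$ is $-2J_aX_{\cH}$ by \eqref{str}. Since $\delta\di\xi^a=12\xi^a$ is vertical, the horizontal part of $\delta\Omega$ is dual to $-12X_{\cH}$. Therefore
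\[
12|m|\int|F|^2=\Big|\int\la\Omega,\di F\wedge\di\bar F\ra\Big|\leq2\int|X_{\cV}|\,|\di F|^2<2\nu\int|F|^2 .
\]
The last inequality is strict because $X_{\cH}\neq0$ and $\di F\neq0$ wherever $F\neq0$.

Thus $|m|<4$, which leaves $|m|=2$. After a permutation $m=(1,-1,0)$ and $p_1=p_2$. In that case $\mathrm{SU}(2)$ acts on $(u_1,u_2)$ from the left, by automorphisms of $\cS(p)$. Its lowering operator maps $F$ to a non-zero eigenfunction of weight $0$.
\end{proof}

\subsection{Reduction to the simplex}
Below $\{i,j,k\}=\{1,2,3\}$. On $P_p$ the $\ell_i$ are the side lengths of a triangle, so we can write
\[
\ell_i=t_j+t_k,\qquad z_k=(1-q_k)t_k
\]
with $t_k\geq0$. Since $\sum z_k=\sum q_i\ell_i=1$, we obtain a surjection $z:\cS(p)\to\Sigma$.

The polynomials on $\bbH^3$ invariant under $T^3\times\mathrm{Sp}(1)$ are generated by the $\ell_i$, the $\la y_i,y_j\ra$ and $\det(y_1,y_2,y_3)$. On $P_p$ these are all polynomials in $z$. By Schwarz's theorem \cite{Sch} the smooth invariant functions on $\cS(p)$ are therefore the functions $f(z)$ with $f\in C^\infty(\Sigma)$.

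We also need a model when $q$ lies on an open edge of $\Sigma$, say $q_3=0$ and $q_1,q_2>0$. Define $y_1,y_2$ on $S^7\subset\bbH^2$ as before and put $y_3=-y_1-y_2$. The same formulas give a Lipschitz map $z:S^7\to\Sigma$. It descends to $S^4=S^7/\mathrm{Sp}(1)$, the sphere of radius $\frac12$.

Let $\di z$ be the uniform probability measure on $\Sigma$. Put $D_kf=\di f_z(\mathbf e_k-z)$, where $\mathbf e_k$ are the vertices of $\Sigma$.

\begin{lema}\label{simplex}
In both cases the normalised Riemannian measure projects to $3\la q,z\ra\di z$, and
\[
|\di f|^2=\frac4{\la q,z\ra}\sum_k(1-q_k)z_k(D_kf)^2
\]
over the interior of $\Sigma$.
\end{lema}
\begin{proof}
The three components of $y_i$ have orthogonal gradients of squared length $4\ell_i/q_i$, and $u_i\mapsto y_i$ sends Lebesgue measure to a multiple of $\di y_i/\ell_i$. Lebesgue measure on $\{y_1+y_2+y_3=0\}$ projects to a multiple of $\ell_1\ell_2\ell_3\,\di\ell$.

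For interior $q$ put
\[
w=\sum_i\ell_i/q_i=\la q,z\ra/(q_1q_2q_3).
\]
The coarea factor of $\sum y_i$ is $(4w)^{3/2}$, and the circle orbits have length proportional to $w^{1/2}$. So the measure of the cone over $\cS(p)$ projects to a multiple of $w\,\di\ell$. On an edge the measure of $\bbH^2$ projects to a multiple of $\ell_3\,\di\ell$, and $\la q,z\ra=q_1q_2\ell_3$. The first claim follows by homogeneity.

To compute $|\di f|^2$ at a point, we may replace $f$ by a linear function $\sum b_i\ell_i$ vanishing there. Then $(1-q_k)D_kf=b_i+b_j$. Put $n_i=y_i/\ell_i$ and
\[
B=-(\ell_1b_2b_3+\ell_2b_3b_1+\ell_3b_1b_2).
\]
Expanding, and using $\sum b_i\ell_i=0$ and $2\la y_i,y_j\ra=\ell_k^2-\ell_i^2-\ell_j^2$, we get
\[
\sum_k(1-q_k)z_k(D_kf)^2=\sum_kt_k(b_i+b_j)^2=B,\qquad\ell_i\ell_j|b_in_i-b_jn_j|^2=\ell_kB .
\]
The Euclidean gradient of $f$ has no radial part at the chosen point. For interior $q$ we remove its components along the gradients of $\sum y_i$ and apply Lagrange's identity:
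\[
\frac{|\di f|^2}4=\sum_i\frac{\ell_ib_i^2}{q_i}-\frac1w\Big|\sum_i\frac{\ell_ib_in_i}{q_i}\Big|^2
=\frac1w\sum_{i<j}\frac{\ell_i\ell_j}{q_iq_j}|b_in_i-b_jn_j|^2=\frac B{\la q,z\ra}.
\]
On an edge,
\[
\frac{|\di f|^2}4=\sum_{i=1,2}\frac{\ell_i}{q_i}|b_in_i-b_3n_3|^2=\frac B{q_1q_2\ell_3}=\frac B{\la q,z\ra}.\qedhere
\]
\end{proof}

The mean value of $|\di f|^2-24f^2$ is consequently
\[
Q_q(f)=12\int_\Sigma\Big(\sum_k(1-q_k)z_k(D_kf)^2-6\la q,z\ra f^2\Big)\di z ,
\]
which is an \emph{affine} function of $q$. The centre $q^0=(\frac13,\frac13,\frac13)$ corresponds to $N(1,1)$, whose base $\mathbb CP^2$ has first non-zero eigenvalue $24$. Hence
\begin{equation}\label{centre}
Q_{q^0}\geq0\quad\text{on}\quad\mathcal F:=\Big\{f\in C^\infty(\Sigma):\int_\Sigma f\,\di z=0\Big\}.
\end{equation}

\subsection{Eigenvalue estimates}
\begin{lema}\label{edge}
If $q$ lies on an open edge of $\Sigma$, then $Q_q$ is positive definite on a subspace of $\mathcal F$ of codimension at most one.
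\end{lema}
\begin{proof}
Let $q_3=0$. By Lemma \ref{simplex}, $\int_\Sigma f\,\di z$ is a positive multiple of $\int_{S^4}f/\ell_3$, and $1/\ell_3\in L^2(S^4)$. Use the stereographic coordinate $v=u_1u_2^{-1}=v_1+v_2\mathrm j$ with $v_1,v_2\in\mathbb C$, and put $R^2=q_1/q_2$. Then
\[
\frac1{q_1\ell_3}=\frac{1+|v|^2}{\sqrt{(|v|^2+R^2)^2-4R^2|v_2|^2}}
=\frac1{2\pi}\int_0^{2\pi}\frac{1+|v|^2}{|v-Re^{\mathrm i\vartheta}\mathrm j|^2}\,\di\vartheta .
\]
Up to a constant, the integrand is the Green function of the conformal Laplacian $\Delta+8$ with pole $Re^{\mathrm i\vartheta}\mathrm j$. So $f\in\mathcal F$ exactly when $(\Delta+8)^{-1}f$ has mean zero on this circle of poles.

Expand $f=\sum_{k\geq0}f_k$ in spherical harmonics and put $a_k=(k+1)(k+2)$. Then $(\Delta+8)f_k=4a_kf_k$, and the $k$-th eigenspace has dimension $d_k=\frac16(2k+3)a_k$. For the normalised measure we have the standard bound $\sup|f_k|\leq\sqrt{d_k}\,\|f_k\|$.

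The function $f$ is invariant under the left action of $T^2$, so $f_1$ is a multiple of $|u_1|^2-|u_2|^2$. Thus $f_1=0$ is a single linear condition. If $f\in\mathcal F$ satisfies it, then
\[
Q_q(f)=4(A-6f_0^2),\qquad A=\sum_{k\geq2}(a_k-8)\|f_k\|^2,\qquad
\frac{|f_0|}2\leq\sum_{k\geq2}\frac{\sqrt{d_k}}{a_k}\|f_k\| .
\]
The Cauchy--Schwarz inequality gives $6f_0^2\leq4\sigma A$, where
\[
\sigma=\sum_{k\geq2}\frac{2k+3}{a_k(a_k-8)}<\sum_{k\geq2}\Big(\frac1{(k+1)^2-5}-\frac1{(k+2)^2-5}\Big)=\frac14 .
\]
Indeed the terms on the right equal $(2k+3)/(a_k^2-10a_k+20)$, and $a_k>10$. So $Q_q(f)\geq4(1-4\sigma)A$, and $A=0$ only if $f=0$.
\end{proof}

The upper bound uses linear trial functions on the orbit space, as was done for other toric Einstein metrics by Hall and Murphy \cite{HM}.

\begin{lema}\label{trial}
For $p\neq(1,1,1)$ the first non-zero eigenvalue of $\Delta_b$ on $T^3$-invariant functions is less than $24$. Along $p=(1,n,n+1)$ its upper limit is at most $16$.
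\end{lema}
\begin{proof}
Let $f=\sum c_kz_k$ with $\sum c_k=0$ and $|c|=1$, so that $D_kf=c_k-f$. For the probability measure $3z_k\di z$, the means of $f$ and $f^2$ are $\frac14c_k$ and $\frac1{20}(1+2c_k^2)$. Put $e=q-q^0$ and $\eta=\sum e_kc_k^2$. By Lemma \ref{simplex} the Rayleigh quotient of $f$ minus its mean is
\[
\frac{2-\frac{12}5\eta}{\frac1{12}+\frac1{10}\eta-\frac1{16}\la e,c\ra^2}.
\]
This is less than $24$ exactly when $\la e,c\ra^2<\frac{16}5\eta$. Writing $c_k=\sqrt{2/3}\cos(\vartheta+2\pi k/3)$ we see that $\vartheta$ can be chosen with $\eta=|e|/\sqrt6$. As $0<|e|<2/\sqrt6$, we then have $\la e,c\ra^2\leq|e|^2<2\eta$.

For $p=(1,n,n+1)$ we have $q\to(1,0,0)$. With $c=(2,-1,-1)/\sqrt6$ the quotient tends to $\frac65\big/\frac3{40}=16$.
\end{proof}

\subsection{Proof of Theorem \ref{main2}}
(i) Write $q=(1-t)q^0+tq'$ with $0<t<1$ and $q'\in\partial\Sigma$. If $q'$ were a vertex, two of the $p_i$ would be equal and larger than the third, contradicting coprimality. So Lemma \ref{edge} applies to $q'$. Together with \eqref{centre} it shows that
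\[
Q_q=(1-t)Q_{q^0}+tQ_{q'}
\]
is positive definite on a subspace of $C^\infty(\Sigma)$ of codimension at most two.

Hence the invariant eigenfunctions with eigenvalue at most $24$ span a space of dimension at most two. The constants and the eigenfunction from Lemma \ref{trial} already span such a space. By Lemma \ref{weights} there is therefore exactly one eigenvalue $\nu(p)$ in $(0,24]$, and $\nu(p)<24$.

As $b_2(\cS(p))=1$, the curvature of $g_1$ is not constant. In that case $\Delta_b>16$ on basic functions of mean zero \cite[section 6.2]{NS2}. Lemma \ref{trial} then gives $\inf\nu(p)=16$, and Theorem NS gives $\Ess(g_s)=0$.

(ii) By (i) and Theorem \ref{main1}(iii) it suffices to check that \eqref{obs} has no non-zero solution on $N(1,1)$. This is known from \cite{NS2}, and we recall why. The eigenfunctions on $\mathbb CP^2$ are $f_A([v])=\la Av,v\ra/|v|^2$ with $A$ Hermitian and trace free, and the mean of $f_A^2f_B$ is $\frac1{30}\tr(A^2B)$. So \eqref{obs} says that $A^2$ is scalar. For a trace free Hermitian matrix of odd size this forces $A=0$. \qed

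\section{Nearly $\G_2$ structures on Eschenburg spaces}\label{twist}
\subsection{Changing the circle}
Let $P\to M$ be a principal circle bundle over a compact $3$-Sasaki manifold, with generator $V_0$, and put $g=g_s$. Let $G$ be a compact connected Lie group acting on $P$, which contains the circle in its centre and preserves $\varphi_s$. Fix a $G$-invariant connection form $\theta$, with $\theta(V_0)=1$ and curvature $F\in\Omega^2M$.

For central $V\in\mathfrak g$ near $V_0$, the function $a=\theta(V)$ is positive and descends to $M$. Let $\bar V$ be the projection of $V$ to $M$. Let $M_V$ be the quotient of $P$ by the flow of $V$, which in general exists only locally. We call $V$ \emph{admissible} if it generates a free circle action, so that $M_V$ is a compact manifold.

The bundle $\ker\theta$ is the pullback of both $TM$ and $TM_V$. This identifies $G$-invariant tensors on $M_V$ with those on $M$. The same applies to spinors, as $\mathbb S\cong\R\oplus TM$. This correspondence is Swann's twist \cite{Sw}.

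\begin{lema}\label{tw}
Let $g'$ be an invariant metric. On invariant tensors and spinors, the Levi-Civita connection of $(M_V,g')$ corresponds to the $g'$-metric connection $\nabla^V$ on $M$ with torsion $\Theta=a^{-1}F\otimes\bar V$. The curvature tensor of $M_V$ corresponds to
\[
R^{\nabla^V}(Y,Z)W-a^{-1}F(Y,Z)\big(\nabla^V_W\bar V+\Theta(\bar V,W)\big).
\]
For admissible $V$, integration of invariant functions over $M_V$ corresponds, up to a constant factor, to integration against $a^{-1}\vol_{g'}$ on $M$.
\end{lema}
\begin{proof}
If $\bar V\equiv0$ there is nothing to prove. Otherwise the Killing field $\bar V$ is non-zero on a dense open set. There we choose local orthonormal frames commuting with $\bar V$. Their horizontal lifts commute with $V_0$ and $V$, so they also project to $M_V$. For members $Y,Z$ of such a frame,
\[
[Y^h,Z^h]=[Y,Z]^h-F(Y,Z)V_0,\qquad V=aV_0+\bar V^h .
\]
Their bracket on $M_V$ is thus $[Y,Z]+\Theta(Y,Z)$. The first two claims follow from the Koszul formula, the definition of curvature and continuity. For the last one integrate along the fibres of $P\to M_V$, for which $a^{-1}\theta$ is a connection form.
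\end{proof}

On invariant metrics the operator $\cG$ of $M_V$ therefore becomes a quasilinear operator $\cG_V$ on $M$. It depends smoothly on $V$, has the same principal part as $\cG$, and equals $\cG$ for $V=V_0$. Lemma \ref{Fred} holds for invariant tensors by averaging. The implicit function theorem, with $V$ as a parameter, gives invariant metrics and maps
\[
g_{V,x}=g+x+y(V,x),\qquad\kappa_V(x)=\Pi\cG_V(g_{V,x})\in\cE^G,\qquad x\in\cE^G,
\]
with $y(V,x)\in\ker\delta\cap\cE^\perp$. They are smooth in $(V,x)$ near $(V_0,0)$, and $\kappa_{V_0}$ is the restriction of $\kappa$ to $\cE^G$.

\begin{pro}\label{twG2}
For $(V,x)$ near $(V_0,0)$ we have $\|\cG_V(g_{V,x})\|_{C^{1,\alpha}}\leq C|\kappa_V(x)|$. If moreover $V$ is admissible and $\kappa_V(x)=0$, then $g_{V,x}$ is induced by a proper nearly $\G_2$ structure on $M_V$.
\end{pro}
\begin{proof}
The Bianchi identity holds on $M_V$. By Lemma \ref{tw} the divergence of $(M_V,g_{V,x})$ is close to $\delta$ as a map $C^{1,\alpha}\to C^{0,\alpha}$. These were the only inputs for \eqref{Bianchi}, so the estimate follows.

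If $\kappa_V(x)=0$, then $g'=g_{V,x}$ solves $\Ric_V(g')-Eg'+\delta^*\delta g'=0$, where $\Ric_V$ is the Ricci tensor on $M_V$. At $g$ the symbol of this system is $h\mapsto\frac12(|\zeta|^2h+(\tr h)\zeta\otimes\zeta)$, which is invertible. So the system is elliptic, and $g'$ is a smooth Einstein metric on $M_V$.

We now repeat the proof of Theorem \ref{est} with invariant sections, along admissible $(V_n,x_n)\to(V_0,0)$. By Lemma \ref{tw} the operators $\hn$, $\hn^*$, $c$ and both Dirac operators of $M_{V_n}$ become operators on $M$ whose coefficients converge uniformly to those for $g$. The normalised measures converge as well. The Killing spinor $\psi$ is invariant, so $-7\mu$ is a simple eigenvalue on invariant spinors, and it perturbs to give invariant eigenspinors $\psi_n\to\psi$ in $H^1$.

The identities \eqref{P1} and \eqref{P2}, and the integration by parts bounding $\lambda_n$, hold on the compact manifold $M_{V_n}$. The form $\di|\psi_n|^2$ is the same on $M_{V_n}$ and on $M$. If the $\psi_n$ were not Killing spinors, we would thus obtain on $M$ the same limit $\Phi$ as before, contradicting Proposition \ref{van}. So $g'$ has a Killing spinor.

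Finally, the curvature of $(M_V,g')$ is close to that of $g$ by Lemma \ref{tw}. Lemma \ref{proper} gives properness.
\end{proof}

\subsection{Proof of Theorem \ref{main3}(i)}
For $u\in P_p$ write $\sqrt{p_i}\,u_i=\alpha_i+\beta_i\mathrm j$. The defining equation of $P_p$ says that $\alpha,\beta\in\mathbb C^3$ are orthogonal and of equal length. After normalisation they are the first two columns of a matrix in $\mathrm{SU}(3)$. This identifies $P_p$ with $\mathrm{SU}(3)$, see \cite{BGM}.

The resulting action of $T^3\times\mathrm{Sp}(1)$ on $\mathrm{SU}(3)$ does not depend on $p$, and we denote its image by $K$. The maximal torus $T$ of $K$ is the torus of two-sided diagonal multiplications, with Lie algebra $\ft=\Lambda\otimes\R$. The centre of $K$ has Lie algebra $\ft_0=\{V_U:U\in\R^3\}$.

Apply Proposition \ref{twG2} with $P=\mathrm{SU}(3)$, $V_0=V_p$ and $G=T$. It suffices to find, for every $V$ near $V_0$, a zero of $\kappa_V$ which tends to $0$ as $V\to V_0$. Then $\mathcal C$ is the union of the cones over these neighbourhoods.

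For $p\neq(1,1,1)$ we have $\cE=0$ by Theorem \ref{main2}, so there is no equation to solve.

Let $p=(1,1,1)$. Then $\cE^T=\cE^K$ is the plane of diagonal trace free Hermitian matrices, which we identify with $\mathbb C$. A cyclic permutation of the coordinates of $\bbH^3$ is an isometry of $g$ and rotates this plane with order three. The quadratic map $\kappa_2$ commutes with this rotation, so $\kappa_2(x)=c\,\bar x^2$ for some $c\in\mathbb C$. By \eqref{k2}, Theorem \ref{main1}(ii) and the proof of Theorem \ref{main2}(ii), we have $c\neq0$. Consequently, for every small disc $\mathbb D$ about $0$ and all $V$ close enough to $V_0$,
\begin{equation}\label{deg}
\deg(\kappa_V,\mathbb D,0)=-2 .
\end{equation}
So $\kappa_V$ has a zero in $\mathbb D$. \qed

\subsection{Killing fields and the proof of Theorem \ref{main3}(ii)}
Fix $V_0=V_p$. Let $\mathfrak k$ be the Lie algebra of Killing fields of a solution $(M_V,g_{V,x})$ with $(V,x)$ near $(V_0,0)$.

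\begin{lema}\label{kill}
The image of $\ft$ in $\mathfrak k$ has dimension three and is its own centraliser. The non-zero weights of $T$ on $\mathfrak k\otimes\mathbb C$ vanish on $V$, and lie in a finite set $\mathcal W$ independent of $(V,x)$.
\end{lema}
\begin{proof}
The kernel of $\ft\to\mathfrak k$ is $\R V$. By properness $\mathfrak k$ preserves the $\G_2$ form, so its isotropy algebras embed in $\mathfrak g_2$. The elements $(k,k)\in\ft$ fix the class $o$ of the identity matrix. They span a plane not containing $V$, hence a Cartan subalgebra of $\mathfrak g_2$. This subalgebra fixes only a line in $T_oM_V$ and is its own centraliser in $\mathfrak g_2$. So the centraliser of $\ft$ in $\mathfrak k$ has dimension at most $1+2$.

The field $X^V$ induced on $M_V$ by $X\in\ft$ corresponds to $\bar X-a^{-1}\theta(X)\bar V$ on $M$. By Lemma \ref{tw} we have $|X^V|+|\nabla X^V|\leq C|X|$ uniformly. Let $Y$ be a complex Killing field with $[X^V,Y]=\mathrm i\chi(X)Y$ for all $X$. Bochner's formula gives $\|\nabla Y\|^2=E\|Y\|^2$, and $[X^V,Y]=\nabla_{X^V}Y-\nabla_YX^V$. Therefore $|\chi(X)|\leq C'|X|$. Only finitely many weights of $T$ satisfy this bound, and clearly $\chi(V)=0$.
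\end{proof}

For a permutation $\pi\in S_3$ define the surjection
\[
L_\pi:\Lambda\to\Z^2,\qquad L_\pi(k,l)=(k_1-l_{\pi(1)},\,k_2-l_{\pi(2)}).
\]
By \cite{Es}, $V=(k,l)$ is free exactly when all $L_\pi V$ are primitive. In that case $H^4(M_V,\Z)$ has order $|\sigma_2(k)-\sigma_2(l)|$, where $\sigma_2$ is the second elementary symmetric polynomial.

Choose $U\in\Lambda$ such that $\chi(U)\neq0$ for all $\chi\in\mathcal W$, and $d_\pi=\det(L_\pi V_0,L_\pi U)\neq0$ for all $\pi$. Put
\[
d=\prod_\pi|d_\pi|,\qquad V_n=(1+nd)V_0+dU .
\]
A prime dividing $L_\pi V_n$ divides $\det(L_\pi V_0,L_\pi V_n)=dd_\pi$, hence $d$. It then divides $L_\pi V_0$, which is impossible. So $V_n$ is free.

The directions of the $V_n$ converge to that of $V_0$. For large $n$ no $\chi\in\mathcal W$ vanishes on $V_n$, and Lemma \ref{kill} gives $\mathfrak k=\R^3$. The order of $H^4(M_{V_n},\Z)$ is asymptotic to $n^2d^2\sigma_2(p)$, so infinitely many homotopy types occur. These metrics have cohomogeneity four, and $\mathfrak k$ contains no copy of $\mathfrak{su}(2)$. \qed

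\subsection{Proof of Theorem \ref{main3}(iii)}
Take $V_0=V_{(1,1,1)}$ and $G=K$. Then \eqref{deg} holds for $V\in\ft_0$ near $V_0$. Choose $U\in\Z^3$ with distinct entries such that $\chi(V_U)\neq0$ for each $\chi\in\mathcal W$ which does not vanish on $\ft_0$. Let
\[
d=\prod_{i<j}|U_i-U_j|,\qquad p=(1+nd)(1,1,1)+dU,\qquad V=V_p/(1+nd),
\]
with $n$ large. As above, the $p_i$ are pairwise coprime, and $M_V=\cS(p)$.

Let $x\in\mathbb D$ be a zero of $\kappa_V$. By Lemma \ref{kill} the compact algebra $\mathfrak k$ of $g_{V,x}$ has rank three, and its centre contains the two dimensional image of $\ft_0$. It also contains $\mathfrak{sp}(1)$, so $\mathfrak k=\R^2\oplus\mathfrak{sp}(1)$.

Suppose that all these metrics were homothetic to the squashed metric of $\cS(p)$. They would then be isometric to it, since the Einstein constants agree. We show that $\kappa_V$ would have a single zero in $\mathbb D$ and that this zero would be non-degenerate, contradicting \eqref{deg}.

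\emph{Uniqueness.} Let $\xi_a$ be the standard generators of $\mathfrak{sp}(1)$ on $M_V$. Any isometry with the squashed metric maps them to the Reeb fields up to a rotation. So the invariant function
\[
\phi_V(x)=\sum_ag_{V,x}(\xi_a,\xi_a)\in C^0(M)
\]
equals the constant $3s^2$ at every zero $x$. For $h=\bfi^{-1}\varepsilon(f)$ on $M=N(1,1)$, the formula in Theorem NS gives
\[
\tr(h|_{\cV})=s^{-3}\varepsilon(f)(\xi_1,\xi_2,\xi_3)=-\tfrac{12}{\sqrt5}f .
\]
Hence $\phi_{V_0}$ has injective differential at $0$. It follows that $\phi_V$ is injective on $\mathbb D$, provided $\mathbb D$ is small and $V$ is near $V_0$. So there is at most one zero.

\emph{Non-degeneracy.} Suppose $\kappa_V(x)=0$ and $\di\kappa_V|_x(\dot x)=0$, and let $\dot g$ be the corresponding derivative of $g'=g_{V,x}$. By the estimate in Proposition \ref{twG2}, $\dot g$ solves the linearised Einstein equation on $(M_V,g')$. Theorem \ref{main2} gives $\Ess(g')=0$. By Lemma \ref{Fred} we therefore have $\dot g=\delta'^*Y$, where $\delta'^*$ is the symmetrised covariant derivative on $(M_V,g')$. By averaging we may take the $1$-form $Y$ to be $K$-invariant.

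By Lemma \ref{kill}, the $K$-invariant Killing forms of $(M,g)$ all come from $\ft_0$. The Killing forms of $(M_V,g')$ coming from $\ft_0$ are close to these. After adding one of them to $Y$, we may assume that $Y$ is orthogonal to the invariant Killing forms of $g$. Then $\|Y\|_{L^2}\leq C\|\delta^*Y\|_{L^2}$ on $(M,g)$, with $C$ independent of $(V,x)$. Since $\delta\dot g=0$, we also have
\[
\|\delta^*Y\|_{L^2}^2=(\delta^*Y,\delta^*Y-\delta'^*Y)_{L^2}.
\]
By Lemma \ref{tw} the operator $\delta^*-\delta'^*$ has order zero and tends to $0$ as $(V,x)\to(V_0,0)$. For large $n$ this forces $Y=0$. Then $\dot g=0$, and so $\dot x=0$. \qed

\end{document}
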